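# Ranks lose no information about the copula: efficiency of the sequential empirical copula process under strong mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Inference on the copula of multivariate observations is usually based on their ranks, through the empirical copula process. Such procedures are known to be valid for strongly mixing data, in particular through the dependent multiplier bootstrap of Bücher and Kojadinovic (*Bernoulli* **22** (2016) 927–968). Whether they can be optimal is a different question. Away from independence it has, as far as we know, been answered only for Gaussian copula models and i.i.d. data. We answer it for every strictly stationary sequence with continuous margins and summable strong mixing coefficients. The main result is that the space of scores is the orthogonal sum of two subspaces: the influence functions of rank statistics, and the scores of changes of the margins. The copula need not be smooth or have a density, and ties are allowed. It follows that the rank likelihood is locally asymptotically normal with the semiparametric efficient information, and that rank tests attain the power envelope of all tests. We also prove a Bernstein–von Mises theorem for the rank likelihood. Its posterior mean is an efficient rank-based estimator in regular copula models, for independent or serially dependent data.

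**Keywords:** Bernstein–von Mises theorem; change-point detection; local asymptotic normality; rank likelihood; semiparametric efficiency; serial dependence

## 1. Introduction

Consider a stretch $\mathbf X_1,\dots,\mathbf X_n$ of a strictly stationary sequence of $d$-dimensional random vectors, $d\ge1$, whose marginal cumulative distribution functions (c.d.f.s) $F_1,\dots,F_d$ are continuous and unknown. Put $U_{ij}=F_j(X_{ij})$. As in Sklar's theorem, the law of the observations splits into the margins and the law $P$ of $(\mathbf U_i)_{i\in\mathbb Z}$. The latter contains the copula $C$ of $\mathbf X_i$ together with all serial dependence, and is the object of interest.

Let $\mathbf R_n=(R_{ij})$ be the array of componentwise mid-ranks, and let $\hat U_{ij}=(R_{ij}-1/2)/n$. The law of $\mathbf R_n$ depends only on $P$. For a function $J$ of $m$ consecutive observations and $s\in[0,1]$, put $N(s)=\lfloor ns\rfloor\wedge(n-m+1)$ and

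$$
\mathbb C_n^\circ(s,J)=\frac1{\sqrt n}\sum_{i=1}^{N(s)}\big\{J(\hat{\mathbf U}_i,\dots,\hat{\mathbf U}_{i+m-1})-\mathrm EJ(\mathbf U_1,\dots,\mathbf U_m)\big\}.\tag{1.1}
$$

For $m=1$ and $J=\mathbf 1(\cdot\le\mathbf u)$ this is, up to the scaling of the ranks, the sequential empirical copula process of Rüschendorf [23].

The *validity* of inference based on such processes is well understood. Segers [24] obtained their asymptotics for i.i.d. data under mild smoothness conditions. Bücher and Kojadinovic [4] treated strongly mixing data and supplied a dependent multiplier bootstrap, which Bücher *et al.* [5] applied to change-point detection. Bücher and Pakzad [6] have since let the dimension grow. All these procedures discard everything except the ranks. It is natural to ask what this costs, compared with the best procedure that uses the raw data without knowing the margins.

At the independence copula the cost is nil, by the classical theory of Hájek and Šidák [14]. Elsewhere the ranks are not uniformly distributed, and that theory does not apply. Bickel *et al.* (see [2], Section 4.7) described the efficient score of a smooth copula model through differential equations, which can rarely be solved. The pseudo-likelihood estimator of Genest, Ghoudi and Rivest [12] is efficient in the bivariate normal model (Klaassen and Wellner [20]), but not in general (Genest and Werker [13]). The sieve estimators of Chen, Fan and Tsyrennikov [8] and, for Markov chains, of Chen, Wu and Yi [9] are efficient. They are not functions of the ranks, and they require smooth marginal densities.

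The closest earlier results concern i.i.d. data from Gaussian copula models. Hoff, Niu and Wellner [17] proved that the rank likelihood is then locally asymptotically normal with the efficient information, and Segers, van den Akker and Werker [25] constructed an efficient rank-based estimator. Both works rely on explicit Gaussian computations. Bickel and Ritov [3] obtained local asymptotic normality of ranks in regression models with one unknown transformation. Hallin and Werker [15] related invariance to efficiency under high-level assumptions. To our knowledge, the question has remained open for general copula families, even for independent observations.

The main aim of this work is to show that the cost is nil in general. The underlying result, Theorem 2.3, assumes only that the strong mixing coefficients are summable. It states that every score splits into two orthogonal parts. One can be recovered from the statistics (1.1). The other can be produced, and hence cancelled, by a change of the margins. As a consequence, the ranks carry exactly the semiparametric efficient information, against stationary and change-point alternatives alike.

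Two by-products may be of separate interest. The first is a central limit theorem conditional on the ranks, which extends Hájek's representation to arbitrary copulas and to time series. The second is a Bernstein–von Mises theorem for the rank likelihood of Hoff [16], whose posterior was shown to be consistent in Gaussian models by Murray *et al.* [21]. For i.i.d. data, it yields an efficient rank-based estimator in every identifiable copula family that is differentiable in quadratic mean with nonsingular Fisher information.

The proof never computes an efficient score. We show that a score orthogonal to all rank statistics satisfies an integration by parts formula along a vector field acting on each margin separately. Mixing turns this into an approximate formula for the whole sample, uniformly over bounded test functions. The flow of the vector field then gives the required change of margins. Passing from a divergence formula to quasi-invariance under a flow is an idea familiar from Cruzeiro [10] and DiPerna and Lions [11], although we use none of their results.

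Section 2 states the orthogonal decomposition. Section 3 deduces the asymptotics of the rank likelihood and the efficiency bounds, and Section 4 gives the efficient estimator. The longer proofs are in three appendices.

Throughout, "$\leadsto$" denotes weak convergence, $P^n$ is the law of $(\mathbf U_1,\dots,\mathbf U_n)$, and $\mathrm E$ and $o_P$ refer to $P$. A *rank statistic* is a function of $\mathbf R_n$, and $\xi$ is a standard normal random variable.

## 2. Ranks and margins as orthogonal complements under strong mixing

For $r\ge1$, let $\alpha_r$ be the supremum of $|P(A\cap B)-P(A)P(B)|$ over $A\in\sigma(\mathbf U_i,i\le0)$ and $B\in\sigma(\mathbf U_i,i\ge r)$. The following condition is in force throughout.

**Condition 2.1.** *The strong mixing coefficients satisfy $\sum_{r\ge1}\alpha_r<\infty$.*

We first define the space of scores. A *local function of width $m$* is a bounded Borel function $f$ on $[0,1]^{md}$, and we write $f_i=f(\mathbf U_i,\dots,\mathbf U_{i+m-1})$. It is *smooth* if it is the restriction of a $C^\infty$ function. Bounded variables $Y,Z$ separated by a lag $r$ satisfy $|\operatorname{Cov}(Y,Z)|\le4\alpha_r\|Y\|_\infty\|Z\|_\infty$. Hence

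$$
\langle f,g\rangle=\sum_{i\in\mathbb Z}\operatorname{Cov}(f_0,g_i)
$$

is a semi-inner product on local functions, and for $f$ of width $m$,

$$
\|f\|^2\le\Big(2m+8\sum_{r\ge1}\alpha_r\Big)\|f\|_\infty^2.\tag{2.1}
$$

Dominated convergence in the series gives a property that we use repeatedly.

**(B)** If uniformly bounded local functions of a common width converge almost surely, then they converge for $\|\cdot\|$.

Let $\mathcal H_0$ be the Hilbert space obtained by taking the quotient and completing. Smooth functions are dense in it, by (B). To allow for changes over time, let $\mathcal H=L^2([0,1];\mathcal H_0)$. We regard $\mathcal H_0$ as the subspace of elements of $\mathcal H$ that are constant in time.

For a local function $J$, put

$$
\mathbb B_n(\mathbf 1_{[0,s]}J)=\frac1{\sqrt n}\sum_{i=1}^{N(s)}(J_i-\mathrm EJ_0).
$$

Extend $\mathbb B_n$ to linear combinations of such elements, which we call *simple*. For simple $f$ we have $\mathrm E\,\mathbb B_n(f)^2\to\|f\|^2$ and $\mathbb B_n(f)\leadsto N(0,\|f\|^2)$. This follows from the central limit theorem of Ibragimov [19] for bounded sequences under Condition 2.1, since sums over disjoint stretches of time are asymptotically independent.

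For general $f\in\mathcal H$, take simple $f^{(k)}\to f$ and set $\mathbb B_n(f)=\mathbb B_n(f^{(k_n)})$. Here $k_n\to\infty$ so slowly that

$$
\limsup_{n\to\infty}\mathrm E\{\mathbb B_n(f)-\mathbb B_n(g)\}^2\le\|f-g\|^2\quad\text{for every simple }g.
$$

This determines $\mathbb B_n(f)$ up to terms tending to zero in $L^2$. The map $\mathbb B_n$ is linear up to such terms, and the central limit theorem carries over to all of $\mathcal H$.

A sequence $(Q_n)$ of laws on $[0,1]^{nd}$ is said to *have score* $f\in\mathcal H$ if

$$
\log\frac{dQ_n}{dP^n}=\mathbb B_n(f)-\frac12\|f\|^2+o_P(1),\tag{2.2}
$$

where $dQ_n/dP^n$ is the density of the absolutely continuous part of $Q_n$. Le Cam's lemmas (van der Vaart [26], Chapter 6) then give the following facts. The sequences $Q_n$ and $P^n$ are mutually contiguous. The densities are uniformly integrable, and the mass of the singular part tends to zero. Finally, $\mathbb B_n(g)\leadsto N(\langle f,g\rangle,\|g\|^2)$ under $Q_n$.

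We turn to the ranks. Write the arguments of a smooth $J$ of width $m$ as $u_{lj}$, with $0\le l<m$ and $1\le j\le d$, and let $\partial_{lj}$ denote the corresponding partial derivatives. Define a local function of width one by

$$
W_J(\mathbf u)=\sum_{l,j}\mathrm E\big[(\partial_{lj}J)_0\{\mathbf 1(u_j\le U_{lj})-U_{lj}\}\big].
$$

The next expansion is of a classical type. It is proved under our assumptions in Appendix A.

**Proposition 2.2 (Linearization of smooth rank statistics).** *For every smooth $J$ and $s\in[0,1]$,*

$$
\mathbb C_n^\circ(s,J)=\mathbb B_n\big(\mathbf 1_{[0,s]}J+sW_J\big)+o_P(1).
$$

Accordingly, let

$$
\mathcal R=\overline{\operatorname{span}}\big\{\mathbf 1_{[0,s]}J+sW_J:\ s\in[0,1],\ J\text{ smooth}\big\},\qquad\mathcal T=\mathcal R^\perp,\tag{2.3}
$$

and write $f^*$ for the orthogonal projection of $f\in\mathcal H$ on $\mathcal R$.

A *change of margins* is a $d$-tuple $\Phi$ of strictly increasing maps from $[0,1]$ into itself. It acts on a sample by applying $\Phi_j$ to every entry of the $j$th component. This replaces the quantile function $F_j^{-1}$ by $F_j^{-1}\circ\Phi_j$, and leaves the ranks and all copulas unchanged. The image of a law $Q$ is denoted by $\Phi Q$.

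The following theorem is our main result. Its proof is in Appendix B.

**Theorem 2.3 (Ranks and margins are complementary).** *Let $f,\tau\in\mathcal H$.*

1. *There are rank statistics $T_n$ with $\mathbb B_n(f)=T_n+o_P(1)$ if and only if $f\in\mathcal R$.*
2. *There are changes of margins $\Phi_n$ such that $(\Phi_nP^n)$ has score $\tau$ if and only if $\tau\in\mathcal T$. They can be chosen so that, whenever a sequence $(Q_n)$ has a score $g$, the sequence $(\Phi_nQ_n)$ has score $g+\tau$.*
3. *For every bounded continuous $\psi:\mathbb R\to\mathbb R$,*
$$
\mathrm E\big[\psi\{\mathbb B_n(f)-\mathbb B_n(f^*)\}\,\big|\,\mathbf R_n\big]\ \longrightarrow\ \mathrm E\,\psi(\|f-f^*\|\,\xi)\quad\text{in }L^1.
$$

By the second assertion, $\mathcal T$ is the full nuisance tangent space for unknown margins, so $f^*$ is the *efficient score* associated with $f$. By the first and third, $\mathbb B_n(f^*)$ is asymptotically all that the ranks reveal about $\mathbb B_n(f)$.

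A few comments on the theorem are in order.

- Nothing is assumed about $P$ beyond Condition 2.1. In particular, the conditions on partial derivatives and on ties used in [4] are not needed.
- Lemma B.1 shows that elements of $\mathcal T$ are constant in time and satisfy an integration by parts formula, (B.1), for certain functions $V_1,\dots,V_d$.
- For i.i.d. data, the space $L_0^2(C)$ of centered square-integrable functions embeds isometrically in $\mathcal H_0$. By Fubini's theorem, an element of $L_0^2(C)$ that satisfies (B.1) for width one satisfies it for all widths. Hence $\mathcal T\subset L_0^2(C)$, and only $m=1$ is needed in (2.3) for scores with values in $L_0^2(C)$. If $C$ has a positive $C^1$ density $c$, elements of $\mathcal T$ take the form $-\sum_j\{V_j'(u_j)+V_j(u_j)\,\partial_j\log c(\mathbf u)\}$ known from [2].
- Irregularities of the copula make $\mathcal T$ smaller, and the ranks exploit them automatically. Suppose that i.i.d. bivariate data have a copula density that is constant on the four quarters of the square, but not on the whole square. Then (B.1) forces $V_1(1/2)=0$, which means that $\mathbf 1(u_1\le1/2)\in\mathcal R$. The number of observations below the true median is thus a function of the ranks, up to $o_P(\sqrt n)$.

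## 3. Local asymptotic normality of the rank likelihood and efficiency bounds

For a law $Q_n$, the *rank likelihood ratio* $L_n$ is $Q_n(\mathbf R_n=\mathbf r)/P^n(\mathbf R_n=\mathbf r)$ evaluated at $\mathbf r=\mathbf R_n$.

**Theorem 3.1 (The ranks carry the efficient information).** *If $(Q_n)$ has score $f$, then*

$$
\log L_n=\mathbb B_n(f^*)-\frac12\|f^*\|^2+o_P(1).
$$

*Moreover, there are changes of margins $\Phi_n$ such that $\bar Q_n=\Phi_nQ_n$ has score $f^*$ and $\mathrm E\,|d\bar Q_n/dP^n-L_n|\to0$.*

Thus, for suitable margins, the likelihood ratio of the complete data is asymptotically that of the ranks. The deduction below follows the pattern of [3] and [17]. The new ingredient is Theorem 2.3.

**Proof.** Apply the second assertion of Theorem 2.3 with $\tau=f^*-f$, and let $\Lambda_n=d\bar Q_n/dP^n$. The ranks have the same law under $Q_n$ and $\bar Q_n$, so $L_n\ge\mathrm E(\Lambda_n\mid\mathbf R_n)$. Since $\mathrm EL_n\le1$ and $\mathrm E\Lambda_n\to1$, the difference tends to zero in $L^1$.

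By the first assertion of Theorem 2.3, $\Lambda_n=T_n+o_P(1)$ for positive rank statistics $T_n$. For every $M$,

$$
\mathrm E\,|\mathrm E(\Lambda_n\mid\mathbf R_n)-\Lambda_n|\le2\,\mathrm E\,|\Lambda_n-T_n\wedge M|.
$$

By uniform integrability of $\Lambda_n$, the right side tends to zero as $n\to\infty$ and then $M\to\infty$. Hence $\mathrm E|L_n-\Lambda_n|\to0$, and the expansion of $\log L_n$ follows from that of $\log\Lambda_n$. ∎

The Neyman–Pearson lemma and Le Cam's third lemma now give the testing bound.

**Corollary 3.2 (Rank tests attain the power envelope).** *Let $(Q_n)$ have score $f$ with $f^*\ne0$. Let $z$ be the upper $\gamma$-quantile of $\xi$, and put $\beta=\Pr(\xi>z-\|f^*\|)$. The rank test rejecting when $\log L_n>z\|f^*\|-\|f^*\|^2/2$ has asymptotic level $\gamma$ and asymptotic power $\beta$, whatever the margins. Any test based on the complete data with asymptotic level at most $\gamma$ under $P^n$ has asymptotic power at most $\beta$ against $\bar Q_n$.*

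For estimation, let $\{P_\theta:\theta\in\Theta\}$, with $\Theta\subset\mathbb R^k$ open, be a family of laws of strictly stationary sequences with uniform margins. Let $P=P_{\theta_0}$.

**Condition 3.3.** *There is $\dot{\boldsymbol\ell}\in\mathcal H_0^k$, with nonsingular Gram matrix, such that $(P^n_{\theta_0+h_n/\sqrt n})$ has score $h^\top\dot{\boldsymbol\ell}$ whenever $h_n\to h$.*

This is ordinary local asymptotic normality of the model with *known* margins. For i.i.d. data, it holds if the family of copulas is differentiable in quadratic mean with nonsingular Fisher information ([26], Theorem 7.2).

It also covers the copula-based Markov chains of Chen and Fan [7] and Beare [1], when the transition kernels are differentiable in quadratic mean with nonsingular information and the stationary law is continuous in total variation (see Höpfner, Jacod and Ladelli [18]). The score is then a square-integrable martingale difference. It belongs to $\mathcal H_0$ because truncation and conditional centering approximate it by bounded martingale differences, on which $\|\cdot\|$ is the $L^2$ norm.

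Let $\dot{\boldsymbol\ell}^*$ be the componentwise projection of $\dot{\boldsymbol\ell}$ on $\mathcal R$, and let $I^*$ be its Gram matrix. Call an estimator $\tilde\theta_n$ *regular* if $\sqrt n(\tilde\theta_n-\theta_0)-h$ has one and the same limit law under all sequences $\Phi_nP^n_{\theta_0+h/\sqrt n}$ that have a score. By Theorem 3.1, such sequences include a locally asymptotically normal family with information $I^*$. The convolution theorem (van der Vaart and Wellner [27], Theorem 3.11.2) gives the last assertion of the next result.

**Corollary 3.4 (Information bound).** *Under Condition 3.3, the rank likelihood is locally asymptotically normal with central sequence $\mathbb B_n(\dot{\boldsymbol\ell}^*)$ and information $I^*$. If $I^*$ is nonsingular, the limit law of every regular estimator based on the complete data is the convolution of $N(0,I^{*-1})$ with some probability measure.*

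Since $\mathcal H_0\ominus\mathcal T$ is the closure of the functions $J+W_J$, the efficient information can be approximated without solving a differential equation:

$$
h^\top I^*h=\sup_{J\text{ smooth}}\frac{\langle h^\top\dot{\boldsymbol\ell},\,J+W_J\rangle^2}{\|J+W_J\|^2},
$$

with $0/0=0$. The denominator is the asymptotic variance of $\mathbb C_n^\circ(1,J)$. It is the kind of quantity that the dependent multiplier bootstrap of [4] is designed to estimate.

**Remark 3.5 (Change-point alternatives).** A local change in the copula at time $\lfloor ns\rfloor$ has a score of the form $f=\mathbf 1_{(s,1]}g$ with $g\in\mathcal H_0$. Write

$$
f=(1-s)g+f^\circ,\qquad f^\circ=\{\mathbf 1_{(s,1]}-(1-s)\}g.
$$

The first term is constant in time, and so is confounded with the unknown copula under the null hypothesis. The second is orthogonal to $\mathcal H_0\supset\mathcal T$, and therefore lies in $\mathcal R$. The information about the change, $\|f^\circ\|^2=s(1-s)\|g\|^2$, is thus the same as if the margins were known. It is approached by the statistics $s\,\mathbb C_n^\circ(1,J)-\mathbb C_n^\circ(s,J)$ as $J\to g$.

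## 4. An efficient estimator based on the rank likelihood

It remains to attain the bound of Corollary 3.4 by an estimator that does not depend on $\theta_0$. Given a prior density $w$ on $\Theta$, the *rank posterior* has density proportional to $w(\theta)P_\theta(\mathbf R_n=\mathbf r)$ at $\mathbf r=\mathbf R_n$. We assume that this expression is measurable in $\theta$, and we let $\hat\theta_n$ be the posterior mean.

**Condition 4.1.**

1. *If the finite-dimensional distributions of $P_{\theta_q}$ converge weakly to those of $P_{\theta_0}$ as $q\to\infty$, then $\theta_q\to\theta_0$.*
2. *There are $A<\infty$ and $a>(k+1)/2$ such that $\alpha_r\le Ar^{-a}$ for all $r\ge1$ under every $P_\theta$.*
3. *The prior has a finite mean, and $w$ is continuous and positive at $\theta_0$.*

**Theorem 4.2 (Bernstein–von Mises theorem for the rank likelihood).** *Under Conditions 3.3 and 4.1, the matrix $I^*$ is nonsingular. Let $\pi_n$ be the rank posterior density of $h=\sqrt n(\theta-\theta_0)$, and let $\varphi_n$ be the density of $N(I^{*-1}\mathbb B_n(\dot{\boldsymbol\ell}^*),I^{*-1})$. Then*

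$$
\int(1+|h|)\,|\pi_n(h)-\varphi_n(h)|\,dh=o_P(1).
$$

*Consequently, whatever the continuous margins,*

$$
\sqrt n(\hat\theta_n-\theta_0)=I^{*-1}\mathbb B_n(\dot{\boldsymbol\ell}^*)+o_P(1)\leadsto N(0,I^{*-1}),
$$

*and $\hat\theta_n$ is regular and semiparametrically efficient.*

The proof is in Appendix C. We close with comments on the scope of the result.

- For i.i.d. data the mixing requirement is void. The assumptions on the model reduce to differentiability in quadratic mean at $\theta_0$, nonsingular Fisher information and identifiability. No derivative of the copula density with respect to $\mathbf u$ is involved.
- For time series, the uniform mixing bound will usually require restricting $\Theta$ to a relatively compact set.
- Equal-tailed posterior intervals for the components of $\theta$ have asymptotically exact coverage. In a fully specified copula model, efficient inference therefore needs no sieve dimension, bandwidth or resampling.
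- The theorem does not cover the maximizer of the rank likelihood, nor discrete margins, and we do not study the cost of computing the posterior.

## Appendix A: Proof of Proposition 2.2

Let $G_j$ be the empirical c.d.f. of $U_{1j},\dots,U_{nj}$, which we identify with the corresponding measure. Put $e_j(v)=\{G_j(v)+G_j(v-)\}/2-v$, so that $\hat U_{ij}-U_{ij}=e_j(U_{ij})$. Below, $K$ denotes constants that do not depend on $n$.

The covariance inequality gives $\mathrm Ee_j(v)^2\le K/n$ for every $v$. Using a grid of about $n^{1/3}$ equally spaced points and monotonicity, we obtain $\mathrm E\|e_j\|_\infty^2\le Kn^{-2/3}$. By Taylor's formula,

$$
\mathbb C_n^\circ(s,J)=\mathbb B_n(\mathbf 1_{[0,s]}J)+\sqrt n\sum_{l,j}\int e_j\,d\nu_{lj}+o_P(1),\qquad
\nu_{lj}=\frac1n\sum_{i=1}^{N(s)}(\partial_{lj}J)_i\,\delta_{U_{i+l,j}}.
$$

The signed measure $\bar\nu_{lj}=\mathrm E\nu_{lj}$ has a bounded Lebesgue density, and

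$$
\sqrt n\sum_{l,j}\int e_j\,d\bar\nu_{lj}=\frac{N(s)}n\,\mathbb B_n(W_J).
$$

Dropping the indices, it remains to show that $\int e\,d(\nu-\bar\nu)=o_P(n^{-1/2})$.

Cut $[0,1)$ into $M=\lceil n^{2/3}\rceil$ intervals $I_c=[v_c,v_{c+1})$ of equal length. For any signs $\epsilon_c$, the variable $n\sum_c\epsilon_c\nu(I_c)$ is a sum of at most $n$ consecutive translates of a local function of width $m$, bounded by $\|\partial_{lj}J\|_\infty$. Its variance is therefore at most $Kn$. Averaging over the signs, a device taken from Rio [22], gives

$$
\sum_c\operatorname{Var}\nu(I_c)\le K/n.
$$

The same bound holds for $G$. Hence $\omega_c=G(I_c)+1/M$ satisfies $\mathrm E\sum_c\omega_c^2\le K/M$.

On $I_c$ we have $|e-e(v_c)|\le\omega_c$, and the total variations of $\nu$ and $\bar\nu$ on $I_c$ are at most $K\omega_c$. By the Cauchy–Schwarz inequality,

$$
\mathrm E\Big|\int e\,d(\nu-\bar\nu)\Big|\le\sum_c\{\mathrm Ee(v_c)^2\operatorname{Var}\nu(I_c)\}^{1/2}+K\,\mathrm E\sum_c\omega_c^2\le K\Big(\frac{\sqrt M}n+\frac1M\Big).
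$$

The right side is $O(n^{-2/3})$, which completes the proof. ∎

## Appendix B: Proof of Theorem 2.3

Fix $\tau\in\mathcal T$ and put $\sigma=\|\tau\|$. Three lemmas lead to a monotone transformation with score $\tau$. The first finds a vector field, the second extends its integration by parts formula along the flow, and the third identifies the likelihood ratio.

**Lemma B.1 (Integration by parts).** *The element $\tau$ belongs to $\mathcal H_0$. The functions $V_j(v)=-\langle\tau,\mathbf 1(u_j\le v)\rangle$ are absolutely continuous and vanish at $0$ and $1$. For every smooth $J$ of any width,*

$$
\langle\tau,J\rangle=\mathrm E(\mathcal DJ)_0,\qquad\text{where }\ \mathcal DJ(u)=\sum_{l,j}V_j(u_{lj})\,\partial_{lj}J(u).\tag{B.1}
$$

**Proof.** Let $\bar\tau=\int_0^1\tau(x)\,dx\in\mathcal H_0$. Orthogonality to $\mathcal R$ reads

$$
\int_0^s\langle\tau(x),J\rangle\,dx=-s\langle\bar\tau,W_J\rangle.
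$$

Taking $s=1$ gives $\langle\bar\tau,J\rangle=-\langle\bar\tau,W_J\rangle$. It follows that $\tau-\bar\tau$ is orthogonal to every $\mathbf 1_{[0,s]}J$, so $\tau=\bar\tau$.

By (B), the set function $A\mapsto\langle\tau,\mathbf 1(u_j\in A)\rangle$ is a finite signed measure on $[0,1]$. It has total mass zero. It vanishes on Lebesgue-null sets because $U_{0j}$ is uniform. This proves the claims about $V_j$, and shows that $\langle\tau,b(u_j)\rangle=-\int_0^1bV_j'$ for bounded Borel $b$. Since $W_J$ is a sum of such functions, Fubini's theorem gives $-\langle\tau,W_J\rangle=\mathrm E(\mathcal DJ)_0$. ∎

The functions $V_j$ need not be Lipschitz, so their flows must be specified. Drop the index $j$ and let $t\ge0$. If $V(u)=0$, put $\phi_t(u)=u$.

On a component $(b,b')$ of the open set $\{V\ne0\}$, let $\Gamma$ be a primitive of $1/V$. Let $\Xi:\mathbb R\to[b,b']$ be its inverse, extended by constants beyond the range of $\Gamma$. Since $V(b)=V(b')=0$, the function $\Xi$ is $C^1$ on $\mathbb R$, with $\Xi'=V\circ\Xi$. Put $\phi_t(u)=\Xi\{\Gamma(u)+t\}$. In words, trajectories stop when they reach a zero of $V$.

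The map $\phi_t$ is nondecreasing and fixes $0$ and $1$. It is $C^1$ in $t$, and it is $C^1$ in $u$ on $\{V\ne0\}$, with

$$
\partial_t\phi_t=V\circ\phi_t\ \text{ on }[0,1],\qquad V\phi_t'=V\circ\phi_t\ \text{ on }\{V\ne0\}.\tag{B.2}
$$

It may have jumps and flat parts. We also write $\phi_t$ for the map on arrays that applies the flow of $V_j$ to each entry of the $j$th component. By (B.2), $\partial_t(J\circ\phi_t)=(\mathcal DJ)\circ\phi_t$ for smooth $J$.

**Lemma B.2 (Integration by parts along the flow).** *For smooth $J$ and $K$ of the same width and $t\ge0$,*

$$
\langle\tau,(J\circ\phi_t)K\rangle=\mathrm E\big[\{(\mathcal DJ)\circ\phi_t\}K+(J\circ\phi_t)\,\mathcal DK\big]_0.
$$

**Proof.** Let $\psi_j:[0,1]\to[0,1]$ be smooth, put $\chi_j=V_j\psi_j'$, and let $\psi$ act entrywise. Applying (B.1) to $(J\circ\psi)K$ gives

$$
\langle\tau,(J\circ\psi)K\rangle=\mathrm E\Big[K\sum_{l,j}\{(\partial_{lj}J)\circ\psi\}\,\chi_j(u_{lj})+(J\circ\psi)\,\mathcal DK\Big]_0.\tag{B.3}
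$$

This identity is preserved under limits in which the $\psi_j$ converge pointwise and the $\chi_j$ converge in $L^1[0,1]$. For the left side this is (B). For the right side it holds because each $U_{lj}$ is uniform. By mollification, (B.3) therefore holds for all absolutely continuous $\psi_j:[0,1]\to[0,1]$.

Let $\eta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $[-1/2,1/2]$ and to $1$ outside $[-1,1]$. Dropping $j$ again, put

$$
\psi^\delta(u)=u+\eta\{V(u)/\delta\}\{\phi_t(u)-u\}.
$$

This function takes values in $[0,1]$. It is absolutely continuous, since $\phi_t$ is $C^1$ on a neighborhood of the compact set $\{|V|\ge\delta/2\}$. As $\delta\downarrow0$, it converges pointwise to $\phi_t$. By (B.2), almost everywhere,

$$
V(\psi^\delta)'=V+\eta(V/\delta)(V\circ\phi_t-V)+(V/\delta)\,\eta'(V/\delta)\,V'\,(\phi_t-\mathrm{id}).
$$

The sum of the first two terms converges boundedly to $V\circ\phi_t$. The last term is at most a constant times $|V'|\,\mathbf 1(0<|V|\le\delta)$, which tends to zero in $L^1$. So (B.3) holds with $\psi=\phi_t$ and $\chi=V\circ\phi_t$, which is the assertion. ∎

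**Lemma B.3 (The flow has score $\tau$).** *Let $P_n'$ be the image of $P^n$ under $\phi_{1/\sqrt n}$. Then $(P_n')$ has score $\tau$.*

**Proof.** Fix $\varepsilon>0$ and a smooth $g$ with $\|g-\tau\|\le\varepsilon$. Put $Z=\mathbb B_n(g)$, which is a smooth function of $(\mathbf U_1,\dots,\mathbf U_n)$. In this proof, functions of width $n$ are evaluated at that sample.

Let $Y$ be any local function of width $n$. By (2.1),

$$
|\langle\tau-g,Y\rangle|\le\varepsilon\Big(2n+8\sum_r\alpha_r\Big)^{1/2}\|Y\|_\infty.
$$

In the series $\langle g,Y\rangle=\sum_i\operatorname{Cov}(g_i,Y)$, the terms for which $g_i$ depends only on the sample add up to $\sqrt n\,\mathrm E(ZY)$. By the covariance inequality, the remaining terms add up to at most a constant times $\|Y\|_\infty$, where the constant depends on $g$ but not on $n$. Hence, for all large $n$ and all $Y$,

$$
\big|n^{-1/2}\langle\tau,Y\rangle-\mathrm E(ZY)\big|\le2\varepsilon\|Y\|_\infty.\tag{B.4}
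$$

Moreover, $n^{-1/2}\mathcal DZ=n^{-1}\sum_i(\mathcal Dg)_i$ converges in $L^2$ to $\mathrm E(\mathcal Dg)_0=\langle\tau,g\rangle$. This limit is within $\sigma\varepsilon$ of $\sigma^2$. So, for large $n$,

$$
\mathrm E\,|n^{-1/2}\mathcal DZ-\sigma^2|\le(\sigma+1)\varepsilon.\tag{B.5}
$$

Let $\zeta:\mathbb R\to[0,1]$ be smooth with compact support. For $\lambda\in[0,1]$, define

$$
k_\lambda(x)=\zeta\{x+(1-\lambda)\sigma^2\}\exp(\lambda x-\lambda^2\sigma^2/2).
$$

Differentiation shows that

$$
\partial_\lambda k_\lambda(x)=xk_\lambda(x)-\sigma^2k_\lambda'(x).\tag{B.6}
$$

The functions $k_\lambda$ and $k_\lambda'$ are bounded, uniformly in $\lambda$. Below, $c_\zeta$ denotes constants that depend only on $\zeta$ and $\sigma$.

Take a smooth $J$ of width $n$ with $|J|\le1$. Put $t=(1-\lambda)/\sqrt n$ and

$$
G(\lambda)=\mathrm E\big[(J\circ\phi_t)\,k_\lambda(Z)\big].
$$

Then

$$
G'(\lambda)=-n^{-1/2}\,\mathrm E\big[\{(\mathcal DJ)\circ\phi_t\}k_\lambda(Z)\big]+\mathrm E\big[(J\circ\phi_t)\,\partial_\lambda k_\lambda(Z)\big].
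$$

Lemma B.2 with $K=k_\lambda(Z)$ gives

$$
n^{-1/2}\,\mathrm E\big[\{(\mathcal DJ)\circ\phi_t\}k_\lambda(Z)\big]=n^{-1/2}\langle\tau,(J\circ\phi_t)k_\lambda(Z)\rangle-\mathrm E\big[(J\circ\phi_t)\,k_\lambda'(Z)\,n^{-1/2}\mathcal DZ\big].
$$

By (B.4) and (B.5), the right side is within $c_\zeta\varepsilon$ of

$$
\mathrm E\big[(J\circ\phi_t)\{Zk_\lambda(Z)-\sigma^2k_\lambda'(Z)\}\big].
$$

In view of (B.6), we obtain $|G'(\lambda)|\le c_\zeta\varepsilon$ for all large $n$, uniformly in $\lambda$ and $J$. Comparing $G(0)$ with $G(1)$ yields

$$
\Big|\int J\,dP_n'-\mathrm E\big[J\,\zeta(Z)e^{Z-\sigma^2/2}\big]\Big|\le c_\zeta\varepsilon+\mathrm E\{1-\zeta(Z+\sigma^2)\}.
$$

The supremum of the left side over $J$ is a total variation norm. The functions of $Z$ that appear are Lipschitz, so $Z$ can be replaced by $B_n=\mathbb B_n(\tau)$ at a further cost of $c_\zeta\varepsilon+o(1)$. Letting $n\to\infty$ and then $\varepsilon\downarrow0$, we get

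$$
\limsup_{n\to\infty}\big\|P_n'-\zeta(B_n)e^{B_n-\sigma^2/2}P^n\big\|_{\mathrm{TV}}\le\mathrm E\{1-\zeta(\sigma\xi+\sigma^2)\}.
$$

Choose $\zeta$ equal to one on $[-M,M]$ and let $M\to\infty$. Since $B_n$ is tight, it follows that $dP_n'/dP^n=e^{B_n-\sigma^2/2}+o_P(1)$. This is (2.2). ∎

**Proof of Theorem 2.3.** *Step 1: removing the flat parts.* Let $\phi_{n,j}$ be the flow of $V_j$ at time $n^{-1/2}$. Let $A_j$ be the countable set of values that it takes more than once, and let $S_j=\phi_{n,j}^{-1}(A_j)$.

The set of samples having some entry $u_{ij}\in A_j$ is $P^n$-null. By Lemma B.3, its $P_n'$-probability tends to zero. Equivalently, with probability tending to one, no $U_{ij}$ lies in $S_j$.

Choose a relatively open set $O_j\supset S_j$ such that $O_j\setminus S_j$ has Lebesgue measure at most $n^{-2}$. Define $\Phi_{n,j}$ as $\phi_{n,j}$ outside $O_j$. On each component of $O_j$, define it by linear interpolation between the values of $\phi_{n,j}$ at the endpoints. A point outside $O_j$ shares its image under $\phi_{n,j}$ with no other point, so $\Phi_{n,j}$ is strictly increasing.

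With probability tending to one, $\Phi_n$ and $\phi_{1/\sqrt n}$ agree on the whole sample. Thus $\|\Phi_nP^n-P_n'\|_{\mathrm{TV}}\to0$, and $(\Phi_nP^n)$ has score $\tau$.

*Step 2: scores add.* We claim that, for every $g\in\mathcal H$,

$$
\mathbb B_n(g)\circ\Phi_n=\mathbb B_n(g)+\langle\tau,g\rangle+o_P(1).\tag{B.7}
$$

Since $V_j$ is uniformly continuous, its flow satisfies $\phi_t(u)=u+tV_j(u)+o(t)$ uniformly in $u$. For $g=\mathbf 1_{[0,s]}J$ with $J$ smooth, Taylor's formula gives

$$
\mathbb B_n(g)\circ\Phi_n-\mathbb B_n(g)=\frac1n\sum_{i=1}^{N(s)}(\mathcal DJ)_i+o_P(1).
$$

By (B.1), this converges in probability to $s\langle\tau,J\rangle=\langle\tau,g\rangle$. Linear combinations of such $g$ are dense. If $\|g-g'\|$ is small, then $\mathbb B_n(g)-\mathbb B_n(g')$ is asymptotically small under both $P^n$ and $\Phi_nP^n$, by Le Cam's third lemma. This proves (B.7).

Now let $(Q_n)$ have score $g$, and put $\Lambda_n=dQ_n/dP^n$. Let $\Psi_n$ be a Borel left inverse of $\Phi_n$. Up to a measure of mass $o(1)$, the law $\Phi_nQ_n$ has density $\Lambda_n\circ\Psi_n$ with respect to $\Phi_nP^n$. By (B.7),

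$$
\log\Lambda_n\circ\Psi_n=\mathbb B_n(g)-\langle\tau,g\rangle-\tfrac12\|g\|^2+o(1)
$$

in $\Phi_nP^n$-probability, and hence in $P^n$-probability by contiguity. Adding the logarithm of $d(\Phi_nP^n)/dP^n$ gives $\mathbb B_n(g+\tau)-\frac12\|g+\tau\|^2+o_P(1)$. So $(\Phi_nQ_n)$ has score $g+\tau$.

*Step 3: the equivalences.* If $f\in\mathcal R$, then Proposition 2.2 and a diagonal argument give rank statistics $T_n$ with $\mathbb B_n(f)=T_n+o_P(1)$.

Next, let $f$ be any element that admits such statistics, and let $\tau'$ be the score of any sequence $(\Phi_n'P^n)$. The law of $T_n$ is the same under $P^n$ and $\Phi_n'P^n$. Its limits under these laws are $N(0,\|f\|^2)$ and $N(\langle f,\tau'\rangle,\|f\|^2)$, so $\langle f,\tau'\rangle=0$.

Letting $f$ range over $\mathcal R$ shows that $\tau'\in\mathcal T$, which completes the second assertion. By Step 1, we may also take $\tau'=f-f^*$. This gives $\|f-f^*\|^2=\langle f,\tau'\rangle=0$, which completes the first assertion.

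*Step 4: the conditional limit.* Let $\tau=f-f^*$, and let $E_n$ be any events determined by $\mathbf R_n$. For $x\in\mathbb R$, let $\Lambda_{n,x}$ be the likelihood ratio of a change of margins with score $x\tau$. Since the law of the ranks is unchanged,

$$
\mathrm E(\mathbf 1_{E_n}\Lambda_{n,x})=P(E_n)+o(1).
$$

Suppose that $(\mathbf 1_{E_n},\mathbb B_n(\tau))\leadsto(Y,B)$ along a subsequence. Uniform integrability gives $\mathrm E(Ye^{xB-x^2\|\tau\|^2/2})=\mathrm EY$ for every $x$. By uniqueness of Laplace transforms, $B$ is independent of $Y$. Hence

$$
\mathrm E\big(\mathbf 1_{E_n}[\psi\{\mathbb B_n(\tau)\}-\mathrm E\psi(\|\tau\|\xi)]\big)\to0.
$$

Take for $E_n$ the event that the conditional expectation of the term in square brackets, given $\mathbf R_n$, is positive, and then its complement. This gives convergence in $L^1$. Since $\mathbb B_n(\tau)=\mathbb B_n(f)-\mathbb B_n(f^*)+o_P(1)$, the third assertion follows. ∎

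## Appendix C: Proof of Theorem 4.2

We combine Theorem 3.1 with Le Cam's testing argument (see [26], Chapter 10). Fix $\nu$ with $k+1<\nu<2a$. We use the following moment inequality (Yokoyama [28]; see also [22], Theorem 6.3). If $(Y_i)$ is stationary and centered, with $|Y_i|\le1$ and $\alpha_r\le Ar^{-a}$, then $\mathrm E|\sum_{i=1}^nY_i|^\nu\le Kn^{\nu/2}$, where $K$ depends only on $A$, $a$ and $\nu$.

*Step 1: uniform concentration of rank statistics.* For a smooth $J$ of width $m$, put

$$
T_n(J)=\frac1n\sum_{i=1}^{n-m+1}J(\hat{\mathbf U}_i,\dots,\hat{\mathbf U}_{i+m-1}).
$$

With $G_j$ as in Appendix A, $\hat U_{ij}$ is the midpoint of the interval $\{p:G_j^{-1}(p)=U_{ij}\}$. By Jensen's inequality,

$$
\frac1n\sum_{i=1}^n|\hat U_{ij}-U_{ij}|\le\int_0^1|p-G_j^{-1}(p)|\,dp=\int_0^1|G_j(v)-v|\,dv.
$$

Since $J$ is Lipschitz, Minkowski's inequality and the moment inequality give

$$
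\sup_{\theta\in\Theta}\mathrm E_\theta|T_n(J)-\mathrm E_\theta J_0|^\nu\le Kn^{-\nu/2}.\tag{C.1}
$$

*Step 2: separation of the parameters.* Let $J$ be a local function and let $h_n\to h$. Under $P_{\theta_0+h_n/\sqrt n}$, the statistic $\mathbb B_n(J)$ converges weakly to a normal law with mean $\langle h^\top\dot{\boldsymbol\ell},J\rangle$. Its variance is bounded, so its mean converges as well. Any sequence $\theta_q\to\theta_0$ has a subsequence of the form $\theta_0+h_n/\sqrt n$ with $h_n$ converging to a unit vector, unless it is eventually constant. Therefore

$$
\mathrm E_\theta J_0-\mathrm E_{\theta_0}J_0=\langle(\theta-\theta_0)^\top\dot{\boldsymbol\ell},J\rangle+o(|\theta-\theta_0|).\tag{C.2}
$$

All $P_\theta$ have uniform margins, so the expectation of $W_J$ does not depend on $\theta$. By (C.2), $\langle h^\top\dot{\boldsymbol\ell},W_J\rangle=0$. If $h^\top\dot{\boldsymbol\ell}\in\mathcal T$, it follows that $h^\top\dot{\boldsymbol\ell}$ is orthogonal to every smooth $J$, and so $h=0$. Thus $I^*$ is nonsingular.

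Choose $k$ smooth functions so close to the components of $\dot{\boldsymbol\ell}$ that the derivative in (C.2) is invertible. These separate $\theta$ from $\theta_0$ at a linear rate in a neighborhood of $\theta_0$.

Outside that neighborhood, finitely many monomials separate $\theta$ from $\theta_0$ uniformly. Otherwise there would be parameters $\theta_q$ outside the neighborhood along which all moments converge to those of $P_{\theta_0}$, contradicting the first part of Condition 4.1. We obtain a finite vector $\mathbf J$ of smooth functions and $c>0$ such that

$$
|\mathrm E_\theta\mathbf J_0-\mathrm E_{\theta_0}\mathbf J_0|\ge c\,(|\theta-\theta_0|\wedge1),\qquad\theta\in\Theta.\tag{C.3}
$$

*Step 3: the tails.* Let $L_n(h)$ be the rank likelihood ratio at $\theta_0+h/\sqrt n$, and put $w_n(h)=w(\theta_0+h/\sqrt n)$. Both are taken to be zero when $\theta_0+h/\sqrt n\notin\Theta$. Consider the rank event

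$$
E_n=\big\{|T_n(\mathbf J)-\mathrm E_{\theta_0}\mathbf J_0|\le M/\sqrt n\big\}.
$$

By (C.1), its complement has $P$-probability at most $KM^{-\nu}$. If $|h|\wedge\sqrt n\ge2M/c$, then (C.1) and (C.3) give

$$
\mathrm E\{\mathbf 1_{E_n}L_n(h)\}\le P_{\theta_0+h/\sqrt n}(E_n)\le K(|h|\wedge\sqrt n)^{-\nu}.
$$

The density $w$ is bounded near $\theta_0$, and $\int(1+|h|)w_n(h)\,dh=O(n^{(k+1)/2})$. Hence, for $\rho\ge2M/c$ and large $n$,

$$
\mathrm E\Big\{\mathbf 1_{E_n}\int_{|h|>\rho}(1+|h|)L_n(h)w_n(h)\,dh\Big\}\le K\big(\rho^{k+1-\nu}+n^{(k+1-\nu)/2}\big).\tag{C.4}
$$

*Step 4: the center.* Put $\mathbf B_n=\mathbb B_n(\dot{\boldsymbol\ell}^*)$ and $\tilde L_n(h)=\exp(h^\top\mathbf B_n-h^\top I^*h/2)$. By Theorem 3.1, for each $h$, the sequence $L_n(h)$ is uniformly integrable and $L_n(h)-\tilde L_n(h)=o_P(1)$. So

$$
\mathrm E\big\{\mathbf 1(|\mathbf B_n|\le M)\,|L_n(h)-\tilde L_n(h)|\big\}\to0.
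$$

For $|h|\le\rho$, this expectation is at most $1+e^{M\rho}$. We apply dominated convergence on $\{|h|\le\rho\}$, and use (C.4) and the Gaussian tails of $\tilde L_n$ outside. Letting $n$, $\rho$ and $M$ tend to infinity in that order, we obtain

$$
\int(1+|h|)\,\big|L_n(h)w_n(h)-\tilde L_n(h)w(\theta_0)\big|\,dh=o_P(1).
$$

The integral $\int\tilde L_n(h)\,dh$ is bounded below by a positive constant, and $\int(1+|h|)\tilde L_n(h)\,dh=O_P(1)$. Normalizing both functions gives the asserted convergence of $\pi_n$, and with it the expansion of $\hat\theta_n$.

Finally, $\hat\theta_n$ is a rank statistic, so its law does not depend on the margins. By Le Cam's third lemma, under $P_{\theta_0+h/\sqrt n}$ the limit law of $\sqrt n(\hat\theta_n-\theta_0)$ is shifted by $I^{*-1}\langle\dot{\boldsymbol\ell}^*,h^\top\dot{\boldsymbol\ell}\rangle=h$. Thus $\hat\theta_n$ is regular, and it attains the bound of Corollary 3.4. ∎
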